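\documentclass{amsart}
\usepackage{amssymb}
\newenvironment{theorem}{\noindent{\sc Theorem.}\itshape}{\medskip}
\newenvironment{lemma}{\noindent{\sc Lemma.}\itshape}{\medskip}
\newenvironment{prop}{\noindent{\sc Proposition.}\itshape}{\medskip}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\HH{{\mathbb H}}
\def\F{{\mathbb F}}
\def\A{{\mathbb A}}
\def\cO{{\mathcal O}}
\def\cH{{\mathcal H}}
\def\bG{{\mathbf G}}
\def\bU{{\mathbf U}}
\def\g{{\mathfrak g}}
\def\fk{{\mathfrak k}}
\def\p{{\mathfrak p}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{On Embedded Balls in Locally Symmetric Spaces of Large Rank}
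\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the Siegel--Weil mean value formula and a family of volume expanding flows to study how the radius in the Kazhdan--Margulis theorem depends on the symmetric space. We prove that every quotient of $SL_n(\R)/SO(n)$ by a discrete group of isometries contains an embedded ball of radius $\log n-C$, and that this is best possible up to the value of the absolute constant $C$. The same holds for the complex and quaternionic special linear groups and for the real and complex symplectic groups. We obtain a logarithmic lower bound for every classical symmetric space whose rank exceeds a constant times the cube of the logarithm of its dimension.
\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the size of the largest ball that can be found in every locally symmetric space of a given type. Let $X$ be an irreducible symmetric space of non-compact type, scaled so that its minimal sectional curvature is $-1$. For a discrete group $\Gamma$ of isometries of $X$, let $\inj_\Gamma(x)$ be half of the smallest displacement of $x\in X$ by a non-trivial element of $\Gamma$. Put
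$$
\rho(X)=\inf_\Gamma\ \sup_{x\in X}\ \inj_\Gamma(x).
$$
The theorem of Kazhdan and Margulis \cite{KM} implies that $\rho(X)>0$. We ask how $\rho(X)$ behaves when the dimension grows.

Wang \cite{Wang} made the theorem quantitative by exhibiting a neighbourhood of the identity in the isometry group, and his constants were computed for all $X$ in \cite{AWW}. An isometry which is far from the identity can still move a point very little, so the passage from the group to the space is costly. For real, complex and quaternionic hyperbolic manifolds, the radii obtained in this way in \cite{Martin}, \cite{FH}, \cite{XWJ}, \cite{Ph} decrease exponentially with the dimension. Philippe \cite{Ph} asks whether the true radius is uniformly bounded, or may even grow. For a fixed $X$ much is known about the thin part and about quotients of large volume \cite{7s}, \cite{GLM}, \cite{FG}, \cite{FHR}, but the constants in these results depend on $X$. The minimal covolumes are known to grow rapidly with the rank \cite{Pr}, \cite{BP}, \cite{Th}, which by itself produces no embedded ball. As far as we know, it was open whether $\rho(SL_n(\R)/SO(n))$ is bounded away from zero.

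We solve the problem up to an additive constant for the special linear and symplectic groups. In particular,
$$
\rho\bigl(SL_n(\R)/SO(n)\bigr)=\log n+O(1).
$$
The precise statements are Theorems~\ref{thm1}, \ref{thm2} and \ref{thm3}. The first gives the lower bound. For a lattice it holds on all but an exponentially small part of the volume, and it applies to every classical $X$ whose rank is not extremely small compared with its dimension. The second shows that the bound is sharp for five families, even among manifolds. The third gives balls of logarithmic radius for the operator norm, which are much larger than the Riemannian ones. We do not treat spaces of bounded rank; see Section~\ref{rem}.

By Margulis's theorem the lattices in question are arithmetic. The difficulty is to obtain estimates which are uniform in the field of definition, the division algebra and the ramification. We divide the elements of a lattice into two classes. An element which differs from a scalar by a matrix of small rank and has small displacement produces a short lattice vector, and short vectors are rare by the mean value formula (Section~3). To every other element we attach a flow on $X$ which expands the volume very fast (Section~4). If such elements often had small displacement, then some point would be moved a short distance by more elements than arithmetic allows (Section~5). The outcome can be compared with Bannai's theorem \cite{Ba} that almost all definite unimodular lattices of large rank have no automorphisms other than $\pm1$.

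\section{Classical groups and their lattices}

\subsection{}\label{spaces}
The letters $c$ and $C$ stand for positive absolute constants which may change from line to line. Let $X$ be the symmetric space of one of the groups $G\subset SL_n(\C)$ in Table~1, taken in its standard complex representation, and let $q$ be the rank of $X$. Every irreducible symmetric space of non-compact type and rank greater than $8$ is of this kind. We assume that
\begin{equation}\label{hyp}
q\ge C_0(\log n)^3,
\end{equation}
where $C_0$ is a sufficiently large absolute constant. In particular, $q$ and $n$ are large.

$$
\def\arraystretch{1.4}
\begin{array}{|c|c|c|c|}
\hline
G & \alpha & r_0 & \theta=\sqrt{\alpha r_0/2}\\
\hline
SL_n(\R),\ SL_n(\C),\ Sp_n(\R),\ Sp_n(\C),\ SU(p,q) & 2 & 1 & 1\\
SL_{n/2}(\HH),\ Sp(p,q),\ SO^*(n) & 1 & 2 & 1\\
SO(p,q),\ SO_n(\C) & 1 & 1 & 1/\sqrt2\\
\hline
\end{array}
$$
\begin{center}{\sc Table 1}\end{center}
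\medskip

A point $x\in X$ is a Cartan decomposition $\g=\fk\oplus\p$ of the Lie algebra of $G$. It determines a hermitian form of determinant one on $\C^n$, for which $\fk$ consists of skew-hermitian and $\p$ of hermitian matrices. We write $|\cdot|$ for the Hilbert--Schmidt norm and $\|\cdot\|$ for the operator norm. If $y=\exp(H)x$ with $H\in\p$, let $\lambda(x,y)\in\R^n$ be the decreasing sequence of the eigenvalues of $H$, and put
$$
\dist(x,y)=|H|,\qquad \delta(x,y)=\|H\|.
$$
The first is a Riemannian distance with minimal curvature $-\alpha$, where $\alpha$ is the squared length of the longest restricted root. Thus $\inj_\Gamma$ is measured in the metric $\sqrt\alpha\,\dist$. The second is also a distance, and the min-max principle gives
\begin{equation}\label{minmax}
|\lambda_i(x,y)-\lambda_i(x',y')|\le\delta(x,x')+\delta(y,y').
\end{equation}
Both distances are invariant under ${\rm Isom}(X)={\rm Aut}(\g)$.

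We call an isometry $\gamma$ {\it linear} if it is induced by conjugation by a matrix $g\in GL_n(\C)$. In this case $\lambda(x,\gamma x)$ is obtained from the logarithms of the singular values of $g$ by subtracting their mean, and we put
$$
r(\gamma)=\min_{z\in\C}\ \rk(g-z).
$$
The linear isometries form a subgroup of index at most $4$ which contains all squares. A non-linear isometry is either an antilinear automorphism of a complex $\g$, or $\g$ has type $A$ and the isometry acts by $Y\mapsto-gY^{T}g^{-1}$.

\subsection{}\label{arith}
Let $\Gamma$ be a lattice in ${\rm Isom}(X)$. By the arithmeticity theorem \cite{Mar} and the classification of classical groups (\cite{PR}, \S2.3), it is described by the following data. There is a number field $k$ of degree $d$ with a distinguished archimedean place $v_0$, a division algebra $D$ with center $E$, and a right $D$-space $V$ of dimension $m$. The algebra $A={\rm End}_D(V)$ has degree $n=m\deg D$. There are two cases.
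\begin{itemize}
\item[-] In the {\it linear case}, $E=k$ and $\bG=SL(V)$.
\item[-] In the {\it unitary case}, $D$ has an involution $\xi\mapsto\bar\xi$ whose fixed field in $E$ is $k$, and $V$ has a non-degenerate $\eta$-hermitian form $\langle\ ,\ \rangle$, with $\eta=\pm1$. We denote its isometry group by $\bU$ and the adjoint involution of $A$ by $\sigma$, and put $\bG=\bU\cap SL(V)$. This includes the orthogonal and symplectic groups.
\end{itemize}
We have $\bG(k_{v_0})=G$, the group $\bG$ is compact at all other archimedean places, and $\Gamma$ is commensurable with the image of an arithmetic subgroup of $\bG(k)$.

Let $\Lambda$ be the group of the elements of $\bG(k)$ which induce elements of $\Gamma$. It is arithmetic, and its image $\Gamma_0$ has finite index in $\Gamma$. The $\cO_E$-span of $\Lambda$ is an order $\cO$ in $A$, which is $\sigma$-invariant in the unitary case.

Let $\Gamma_1$ be the group of linear elements of $\Gamma$. Such an element conjugates a Zariski dense subgroup of $\Lambda$ into $\Lambda$, so it preserves $A$ and commutes with $\sigma$. By the Skolem--Noether theorem it is induced by some $a\in A^\times$, and $\sigma(a)a\in k^\times$ in the unitary case.

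\subsection{}\label{emb}
Each embedding $\tau:E\to\C$ extends to a representation of $A$ on $\C^n$. At most four embeddings lie over $v_0$. They give the standard representation of $G$, its dual or their complex conjugates, so a point $x\in X$ provides each of them with a hermitian form. The other embeddings occur only in the unitary case, and for them we use a positive definite $\bU$-invariant form.

Let $a\in A^\times$ induce $\gamma\in\Gamma_1$. Some power of $a$ lies in $E^\times\Lambda$. Hence the eigenvalues of $a$ divided by an $n$-th root of $\Nrd(a)$ are algebraic units. Their absolute values are at most $e^{\delta(x,\gamma x)}$ over $v_0$, and are equal to $1$ at the other embeddings.

Finally, if a subset of $X$ is invariant under a subgroup $\Delta$ of finite index in $\Gamma$, its {\it relative volume} is the proportion of $\Delta\backslash X$ which it occupies. Mean values of functions are understood in the same way.

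\section{The mean value formula}

\subsection{}\label{norms}
Put $V_\R=V\otimes_\Q\R$ and $M=\dim_\Q V\ge n$. Choose a positive involution $\dagger$ of $D_\R$, commuting with the bar in the unitary case. Choose a Euclidean structure on $V_\R$ such that $(v\xi,w)=(v,w\xi^\dagger)$.

In the unitary case let $b(v,w)=\Tr_{E/\Q}\trd\langle v,w\rangle=(v,Jw)$. Then $J(w\xi)=(Jw)\bar\xi^\dagger$, so the positive operator $|J|=(\eta J^2)^{1/2}$ is $D$-linear. Replacing $(v,w)$ by $(v,|J|w)$, we may assume that $J$ is orthogonal. Thus $b$ identifies $V_\R$ isometrically with its dual.

In both cases $A_\R$ and $\bG(k\otimes\R)$ are closed under taking adjoints, so the Euclidean structure determines a point of $X$. Translating by the connected group, we obtain a norm $|\cdot|_x$ for every $x\in X$. With this norm $V_\R\otimes\C$ is an orthogonal sum of $M/n$ of the hermitian $A$-modules $\C^n$ from Section~\ref{emb}.

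\subsection{}
Assume that $m\ge10$. Let $L\subset V$ be a $\Z$-lattice, and let $\Phi$ be the product of $e^{-\pi|v|^2}$ on $V_\R$ and the characteristic function of $L\otimes\widehat\Z$. Let $\psi$ be the standard character of $\A_\Q/\Q$. In the unitary case put $\cH=\{\xi\in D\mid\bar\xi=\eta\xi\}$. Then the mean value of
$$
\Theta(x)=\sum_{v\in L\setminus\{0\}}e^{-\pi|v|_x^2}
$$
is equal to
\begin{equation}\label{SW}
\sum_{\xi\in\cH}\ \int_{V_\A}\Phi(v)\,\psi\bigl(b(v,v\xi)\bigr)\,dv,
\end{equation}
where $V_\A/V$ has volume one. In the linear case the same holds with the single term $\xi=0$.

We explain how this follows from Weil's results. Let $\bG'$ be the simply connected cover of $\bG$, and let $f(g)$ be the mean value of $\sum_{v\ne0}\Phi((hg)^{-1}v)$ over $h\in\bG'(k)\backslash\bG'(\A)$. By strong approximation, the mean value of $\Theta$ is $f(1)$. In the linear case $f(1)=\int\Phi$ by \cite{W1}, Chapter~III. In the unitary case Th\'eor\`eme~5 of \cite{W2}, which applies when $m>4$, says that the mean value of $\sum_{v\neq0}\Phi(g^{-1}v)$ over $\bU(k)\backslash\bU(\A)$ is \eqref{SW}. This is also the mean value of $f$, so it suffices to see that $f$ is constant on $\bU(\A)$.

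The stabilizer of a vector $v\in V$ contains the isometry group of a non-degenerate subspace of dimension $m-2$. At a finite place $w$ this group realizes all values of the reduced norm and the spinor norm on $\bU(k_w)$. Hence $\bG'(k_w)v=\bU(k_w)v$, and the invariant measure on this orbit, being the gauge measure, is $\bU(k_w)$-invariant. Unfolding $f$ into orbital integrals, we see that it is invariant under $\bU(\A_f)$. It is also lower semicontinuous, left invariant under $\bU(k)$, and right invariant under a maximal compact subgroup of $\bU(k\otimes\R)$. The closure of $\bU(k)$ in $\bU(k\otimes\R)$ contains the identity component, by the Cayley transform. So $f$ is constant.

\subsection{}\label{short}
\begin{prop}
Let $m\ge10$. Outside a set of relative volume $e^{-M}$, every non-zero $v\in L$ satisfies $|v|_x\ge c\sqrt M\,\covol(L)^{1/M}$. The same is true for the dual lattice $L^*$.
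\end{prop}

\begin{proof}
The dual space is of the same kind as $V$, so it is enough to treat $L$. Rescale the norm so that $\covol(L)=Y^M$, where $Y=4e^{2\pi+2}$. In the unitary case we rescale $b$ at the infinite place accordingly; equivalently, we keep $b$ and give the two copies of $V_\R$ below mutually inverse scale factors. We shall show that the mean value of $\Theta$ is at most $(2/\sqrt Y)^M$. A vector of length at most $\sqrt M$ contributes at least $e^{-\pi M}$ to $\Theta$, so the proposition will follow from Markov's inequality.

In the linear case the mean value is $Y^{-M}$. In the unitary case identify $L^*$ with a lattice in $V$ by means of $b$, and give it the dual norm. Then $L\oplus L^*$ has covolume one. For $\xi\in\cH$ consider its sublattice
$$
L_\xi=\{(v,2v\xi)\mid v\in L,\ 2v\xi\in L^*\}
$$
of rank $M$. Let $B_\xi$ be the map $v\mapsto2v\xi$ from the first copy of $V_\R$ to the second. The archimedean factor of the $\xi$-th term of \eqref{SW} is a Gaussian integral of absolute value $\det(1+B_\xi^{T}B_\xi)^{-1/4}$. The finite factor is $Y^{-M}$ times a normalized Gauss sum. By squaring out, that sum has absolute value at most $[L:L\cap B_\xi^{-1}L^*]^{-1/2}$. So the term is at most
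$$
Y^{-M}\bigl(Y^M/\covol(L_\xi)\bigr)^{1/2},\qquad\text{and}\quad\covol(L_\xi)\ge Y^M.
$$

We count the $\xi$ with $\covol(L_\xi)\le T^M$. The real span of $L_\xi$ is the image of an isometric embedding $v\mapsto(v\zeta_1,v\zeta_2)$ with $\zeta_1,\zeta_2\in D_\R$. These embeddings lie in the unit ball, for the operator norm, of a space of dimension $2M/m\le M/5$. If $\xi\ne\xi'$, then $\xi-\xi'$ is invertible, so $L_\xi+L_{\xi'}$ has finite index in $L\oplus L^*$. If the two embeddings are at distance $t$, it follows that
$$
1\le\covol(L_\xi)\covol(L_{\xi'})\,t^M.
$$
Hence $t\ge T^{-2}$, and there are at most $(3T^2)^{M/5}$ such $\xi$. Summing over dyadic ranges of $T$, we bound \eqref{SW} by
$$
Y^{-M}\sum_{j\ge0}(12\cdot4^jY^2)^{M/5}\,2^{-jM/2}\le2\,Y^{-M}(12Y^2)^{M/5}\le(2/\sqrt Y)^M.\qedhere
$$
\end{proof}

\subsection{}\label{small}
\begin{prop}
There is an absolute $c_0>0$ such that, outside a set of relative volume $2e^{-n}$, every $\gamma\in\Gamma_1$ with $1\le r=r(\gamma)\le n/10$ satisfies
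$$
\dist(x,\gamma x)\ge\sqrt{2r(1-2r/n)}\,\log\frac{c_0n}{r},\qquad
\delta(x,\gamma x)\ge\frac12\log\frac{c_0n}{r}.
$$
Moreover, every such $\gamma$ has $r\ge r_0$.
\end{prop}

\begin{proof}
Let $a\in A^\times$ induce $\gamma$. It has a unique eigenvalue with an eigenspace of dimension greater than $n/2$, and this eigenvalue therefore lies in $E$. After scaling we have $\rk(a-1)=r$. This rank is divisible by $\deg D$, so $m\ge10$. In the second row of Table~1 the algebra $D$ ramifies over $v_0$, so $r$ is even. This gives $r\ge r_0$.

In the unitary case the scalar $\sigma(a)a-1$ has rank at most $2r$, so $a\in\bU(k)$. Since $1$ is an eigenvalue of $a$, the norm $\Nrd(a)$ is a unit by Section~\ref{emb}. The elements of $A^\times$ which have unit norm and induce elements of $\Gamma$ form a group, containing $\cO_E^\times\Lambda$ with finite index. Fix a lattice $L\subset V$ invariant under this group, and let $x$ satisfy the conclusion of Proposition~\ref{short} for $L$ and $L^*$.

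The endomorphism $a-1$ of $L$ has rank $s=rM/n$. The norm of its $s$-th exterior power is the product of the covolumes of two lattices of rank $s$: its image in $L$, and the annihilator of its kernel in $L^*$. Minkowski's theorem for these two lattices gives
$$
cM\le s\,\|{\textstyle\bigwedge^s}(a-1)\|^{1/s},
$$
and the same holds for $a^{-1}$.

Let $e^{t_1},\dots,e^{t_n}$ be the singular values of $a$ at $x$ in the standard representation. On each of the $M/n$ summands of $V_\R\otimes\C$ we have
$$
\|{\textstyle\bigwedge^r}(a-1)\|\cdot\|{\textstyle\bigwedge^r}(a^{-1}-1)\|\le4^r\exp\sum_i|t_i|.
$$
Multiplying these inequalities, we obtain $(cn/r)^2\le4\exp(\frac1r\sum|t_i|)$, that is,
$$
\sum_i|t_i|\ge2r\log(c_0n/r).
$$
At most $2r$ of the $t_i$ are non-zero, because $a^*a-1$ has rank at most $2r$. Hence $\sum t_i^2\ge(\sum|t_i|)^2/2r$, and subtracting the mean decreases this sum by $(\sum t_i)^2/n\le(2r/n)\sum t_i^2$. This proves the first inequality. The second follows because one of the $t_i$ is zero and another has $|t_i|\ge\log(c_0n/r)$.
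\end{proof}

\section{Expanding flows}

\subsection{}\label{casimir}
All representations of $\g$ below are finite dimensional, and carry an inner product for which $\fk$ is skew-adjoint and $\p$ is self-adjoint. Let $\{H_i\}$ be an orthonormal basis of $\p$.
\medskip

\begin{lemma}
There is $\kappa\ge cq$ such that $\sum_i|H_iw|^2\ge\kappa|w|^2$ for every representation of $\g$ and every vector $w$ orthogonal to the invariants.
\end{lemma}

\begin{proof}
We may assume that the representation is irreducible and non-trivial. If $\{Y_j\}$ is an orthonormal basis of $\fk$, then
$$
\sum_i|H_iw|^2+\sum_j|Y_jw|^2=\omega|w|^2,
$$
where $\omega$ is the Casimir eigenvalue. The formula for $\omega$ in terms of the highest weight gives $\omega\ge cn$.

For $Y\in\fk$ we have $\sum_i|[Y,H_i]|^2\ge cq|Y|^2$. Indeed, for $SO(p,q)$, $SU(p,q)$ and $Sp(p,q)$ with $p\ge q$, the $\fk$-module $\p$ is a space of $p\times q$ matrices. In the other cases it is the adjoint module or a (traceless) symmetric or exterior square, and the inequality holds with $n$ in place of $q$. Choosing the $Y_j$ to diagonalize this quadratic form on $\fk$, we get
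$$
cq\sum_j|Y_jw|^2\le\sum_{i,l}\bigl|[H_i,H_l]w\bigr|^2\le4\sum_{i,l}|H_iH_lw|^2\le4\omega\sum_l|H_lw|^2.
$$
Therefore $|w|^2\le(1/\omega+4/cq)\sum_i|H_iw|^2$.
\end{proof}

\subsection{}
Let $W$ be a real or complex irreducible representation of dimension $N$, with the norms $|gw|_{gx}=|w|_x$. Let $U\subset W$ be a subspace of dimension $u$. Define $\phi_U(x)$ to be the logarithm of the norm at $x$ of a generator of $\bigwedge^uU$. If $P$ is the orthogonal projection onto $U$ at $x$, then the first two derivatives of $\phi_U(\exp(tH)x)$ at $t=0$ are $-\tr_W(PH)$ and $|[H,P]|^2$.

The projection of $P$ to the invariants in ${\rm End}(W)$ is self-adjoint, so it is the scalar $u/N$. Lemma~\ref{casimir}, applied to ${\rm End}(W)$, gives
\begin{equation}\label{lap}
\dv\nabla\phi_U\ge\kappa\,\frac{u(N-u)}{N}.
\end{equation}
Functions of this kind are familiar from the non-divergence estimates of Eskin and Margulis \cite{EM}. Here we shall use their gradient flows.

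The orthogonal projection from hermitian matrices to $\p$ consists in removing the trace and averaging over maps $H\mapsto\pm gHg^{-1}$ and $H\mapsto\pm g\bar Hg^{-1}$ with $g$ unitary. So it has norm at most $2$ for both the operator norm and the trace norm. The trace norm of ${\rm ad}\,H$ on $\g$ is at most $4n$ times that of $H$. Hence the vector fields
$$
Z_U=\tfrac12\nabla\phi_U\quad(U\subset\C^n),\qquad Z_U=\tfrac1{8n}\nabla\phi_U\quad(U\subset\g)
$$
satisfy $\|Z_U\|\le1$. In time $t$ their flows move points by at most $t$ in the metric $\delta$.

\subsection{}\label{assign}
Let $0<\eps\le1/100$. We call $\gamma\in\Gamma$ {\it $\eps$-small} if it is linear and $r(\gamma)<\eps n$, and {\it $\eps$-large} otherwise.
\medskip

\begin{lemma}
To each $\eps$-large $\gamma$ one can attach a non-empty set of at most $n$ subspaces $U$ of $\C^n$ or $\g$ with $\dv Z_U\ge\eps\kappa n/8$, equivariantly under conjugation by $\Gamma_0$.
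\end{lemma}

\begin{proof}
Suppose first that $\gamma$ is induced by $g\in SL_n(\C)$, and let $r=r(\gamma)\ge\eps n$. Multiplying a polynomial $F$ by a linear factor increases $\dim\ker F(g)$ by at most $n-r$. So some $U=\ker F(g)$ has dimension between $r/2$ and $n-r/2$, and $\dv Z_U\ge\kappa r/8$ by \eqref{lap}. Fix such a pair $(g,F)$ for each conjugacy class. To an element of the class we attach the kernels of $F$ on those of its $n$ lifts which are conjugate to $g$.

If $\gamma$ is not linear and $\gamma^2$ is $\eps$-large, we use the subspaces attached to $\gamma^2$.

It remains to consider a non-linear $\gamma$ for which $\gamma^2$ is $\eps$-small. Put $N=\dim_\R\g\ge n(n-1)/2$. The kernel of $\gamma^2-1$ on $\g$ has codimension at most $4\eps n^2\le N/12$. We claim that each of the kernels of $\gamma\pm1$ has dimension at most $2N/3$. If $\gamma$ is antilinear, they are exchanged by $i$, and the claim is clear. If $\gamma(Y)=-gY^Tg^{-1}$, then $Z=Yg$ satisfies $hZ^T=\pm Z$, where $h=g(g^T)^{-1}$. After a change of basis $h$ is lower triangular, and then there is no non-zero strictly upper triangular solution. So the solutions form a space of complex dimension at most $n(n+1)/2$, which proves the claim.

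Thus $U=\ker(\gamma-1)\subset\g$ has dimension between $N/4$ and $2N/3$. By \eqref{lap}, $\dv Z_U\ge3\kappa N/(128n)\ge\eps\kappa n/8$.
\end{proof}

\section{Counting elements of small displacement}

\subsection{}\label{slopes}
Deep in a cusp the number of elements of bounded displacement is unbounded. We begin by showing that such points are rare. Assume in this subsection that $k$ has only one archimedean place, so that $d\le2$.

In the linear case let $W$ be the space of elements of $A$ of reduced trace zero. In the unitary case let $W$ be either of the two eigenspaces of $\sigma$ in that space. Then $W_\R$ is an irreducible real representation of $\g$. We give it the norm whose square is the sum of the squared Hilbert--Schmidt norms over all embeddings of $E$. The form $\Tr_{E/\Q}\trd(ww')$ is non-degenerate on $W$, integral on $L=\cO\cap W$, and bounded by $|w|_x|w'|_x$.

The degree of a Euclidean lattice is minus the logarithm of its covolume, and its slope is the degree divided by the rank. We use the Harder--Narasimhan filtration and its extreme slopes $\mu_{\max}$ and $\mu_{\min}$ (see \cite{Gr}). For the standard representation of $SL_n(\Z)$, Shapira and Weiss \cite{ShW} showed by a mean value argument that almost all lattices are semistable. For $L$ we argue differently.
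\medskip

\begin{prop}
Outside a set of relative volume $e^{-cq}$, every non-zero sublattice of $L$ has slope at most $1$.
\end{prop}

\begin{proof}
Let $N=\rk L\le4n^2$. Let $0=U_0\subset\dots\subset U_s=L$ be the filtration at $x$, with successive quotients of ranks $n_j$ and slopes $\mu_1>\dots>\mu_s$. If $\mu_j>0$, then the trace form gives a map $U_j\to U_j^*$ of norm at most one, from a lattice with positive slopes to a lattice with negative slopes. This map is zero. So $U_j$ is isotropic and $\rk U_j\le N/2$. In particular, $\mu_s\le0$.

Choose a bounded, smooth, non-decreasing function $h$ which vanishes on $(-\infty,0]$ and satisfies
$$
h'\le\kappa(h+1)/16,\qquad h(1)\ge e^{\kappa/32}-1.
$$
Consider the vector field
$$
Z=\sum_U\bigl(h(\mu_{\max}(L/U))-h(\mu_{\min}(U))\bigr)^{-}\ \nabla\deg U,\qquad t^-=\max(-t,0),
$$
where $U$ runs over the proper non-zero primitive sublattices of $L$. Only members of the filtration with positive degree contribute. So the sum is locally finite, and $Z$ is bounded, locally Lipschitz and $\Gamma_0$-invariant.

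Locally, the filtration is determined by the signs of finitely many real analytic functions. It is therefore locally constant almost everywhere, and there
$$
Z=\sum_{j<s}\bigl(h(\mu_j)-h(\mu_{j+1})\bigr)\nabla\deg U_j=\sum_jn_jh(\mu_j)\nabla\mu_j.
$$
We have $|\nabla\mu_j|\le2$, because $H\in\p$ acts on $W_\R$ with operator norm at most $2\|H\|$. Also $\deg U_j=-\phi_{U_j}$ up to a constant. So \eqref{lap} and summation by parts give
$$
\dv Z\le4\sum_jn_jh'(\mu_j)-\frac\kappa2\sum_jn_jh(\mu_j)\le\frac\kappa4\Bigl(N-\sum_jn_jh(\mu_j)\Bigr).
$$

Both $Z$ and its divergence are bounded, and the quotient is complete and has finite volume. Hence $\dv Z$ has mean value zero. It follows that the mean value of $h(\mu_1)$ is at most $N$. The set where $\mu_1>1$ thus has relative volume at most $N/h(1)$, which is at most $e^{-cq}$ by \eqref{hyp}.
\end{proof}

We call $x$ {\it good} if it satisfies the conclusion of the proposition for each choice of $W$. If $k$ has several archimedean places, all points are called good.

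\subsection{}\label{count}
\begin{prop}
Let $x$ be good, $\delta(x,y)\le d$ and $\ell\ge1$. The number of $\gamma\in\Gamma$ with $\delta(y,\gamma y)\le d\ell$ is at most
$$
\exp\bigl(e^{C\ell}\,dn(\log n)^2\bigr).
$$
\end{prop}

The point is that the exponent is nearly linear in $n$, while the order $\cO$ has rank at least $dn^2$.

\begin{proof}
We shall use the following consequence of the pigeonhole principle. If $B_\tau\ge1$, then at most $\prod_\tau CB_\tau$ elements $\beta\in\cO_E$ satisfy $|\tau(\beta)|\le B_\tau$ for all $\tau$. Let $S$ be the set of $a\in\Lambda$ with $\delta(y,ay)\le d\ell$. We first bound $\#S$.
\medskip

\noindent{\bf 1.} Suppose that $k$ has several archimedean places. We use the polynomial method, as in the work of Frankl and Wilson \cite{FW}. Put $f=[E:\Q]$, so that $d\le f\le2d$.

For distinct $a,a'\in S$ the algebraic integer $\trd(a^{-1}a')-n$ is non-zero, since $a^{-1}a'$ is unitary at some embedding. Its norm has absolute value at most $(2n)^fe^{8d\ell}\le(2ne^{8\ell})^f$. So it is not divisible by a rational prime $p$ with $2ne^{8\ell}<p\le4ne^{8\ell}$.

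For $a\in S$ and $z\in\cO/p\cO\cong\F_p^{fn^2}$, let $t_1(z),\dots,t_f(z)$ be the coordinates of $\trd(a^{-1}z)-n$ in $\cO_E/p\cO_E$. The polynomial $\prod_j(1-t_j(z)^{p-1})$ is $1$ at $a$ and $0$ at the other elements of $S$. These polynomials are linearly independent and have degree at most $fp$. Hence
$$
\#S\le\binom{fn^2+fp}{fp}\le(3n)^{fp}.
$$

\noindent{\bf 2.} Suppose that $k$ has one archimedean place. The reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RS} states that if all sublattices of a lattice $L'$ of rank $N$ have covolume at least one, then
$$
\sum_{w\in L'}e^{-\pi t^2|w|^2}\le3/2,\qquad t=10(\log N+2).
$$
At the point $y$ all slopes of $L=\cO\cap W$ are at most $1+2d\le5$, so the theorem applies to $e^5L$. Hence, for $T\ge1$, the lattice $L$ has at most $\exp(CT^2(\log n)^2)$ vectors of length at most $T$.

The elements of $S$ and their inverses have length at most $2\sqrt n\,e^{2\ell}$. Their reduced traces take at most $(Cne^{2\ell})^4$ values. If $a$ and $a'$ have the same trace, then $w=a-a'$ lies in $L$ in the linear case. In the unitary case $w$ is determined by the lattice vectors $w\pm\sigma(w)$. Taking $T=C\sqrt n\,e^{2\ell}$, we obtain the required bound for $\#S$.
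\medskip

\noindent{\bf 3.} The index $[\Gamma_1:\Gamma_0]$ can be arbitrarily large, so we have to bound the number of cosets which occur. Let $a_1,\dots,a_B\in A^\times$ induce elements of $\Gamma_1$ which have $\delta$-displacement at most $d\ell$ at $y$ and lie in distinct left cosets of $\Gamma_0$.

Suppose that $a=a_i^{-1}a_j$ has non-zero reduced trace, and consider
$$
\beta=\trd(a)^n/\Nrd(a),\qquad\beta'=\trd(a)\trd(a^{-1}).
$$
If we scale $a$ to have trace one, then $\Nrd(a)=1/\beta$ and, in the unitary case, $\sigma(a)a=1/\beta'$. So the pair $(\beta,\beta')$ determines the left coset of $\Gamma_0$ defined by $a$. By Section~\ref{emb}, both numbers are algebraic integers. Their conjugates are at most $(ne^{2d\ell})^n$ in absolute value over $v_0$, and at most $n^n$ elsewhere. Hence the pair takes at most $Q=\exp(C\ell\,dn\log n)$ values.

Thus each row of the matrix $(\trd(a_i^{-1}a_j))$ has at most $Q$ non-zero entries. By Tur\'an's theorem, it has a diagonal principal submatrix of size at least $B/2Q$. The diagonal entries are $n$, so the corresponding $a_j$ are linearly independent over $E$. We conclude that $B\le2n^2Q$.

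Within one coset, the elements of displacement at most $d\ell$ are no more numerous than the elements of $\Gamma_0$ of displacement at most $2d\ell$. This proves the proposition for $\Gamma_1$. The same observation applies to the at most four cosets of $\Gamma_1$ in $\Gamma$.
\end{proof}

\subsection{}\label{large}
\begin{prop}
Let $0<\eps\le1/100$ and $R,\ell\ge1$.
\begin{itemize}
\item[1)] The good points $x$ at which some $\eps$-large $\gamma$ has $\dist(x,\gamma x)\le R$ have relative volume at most
$$\exp\bigl(CnR^3+Cdn(\log n)^2-\eps\kappa dn/8\bigr).$$
\item[2)] The good points $x$ at which some $\eps$-large $\gamma$ has $\delta(x,\gamma x)\le\ell$ have relative volume at most
$$\exp\bigl(e^{C\ell}dn(\log n)^2-\eps\kappa dn/8\bigr).$$
\end{itemize}
\end{prop}

\begin{proof}
Let $\mathcal U$ be the countable set of all subspaces given by Lemma~\ref{assign}. Let $\Sigma\subset X\times\mathcal U$ consist of the pairs $(x,U)$ such that $x$ is good and $U$ is attached to an element $\gamma$ as in the statement. Let $F_U$ be the flow of $Z_U$ for time $d$, and let $\Delta\subset\Gamma_0$ be a torsion-free subgroup of finite index.

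The map $(x,U)\mapsto(F_Ux,U)$ is a bijection of $\Delta\backslash(X\times\mathcal U)$ which multiplies volume by at least $\exp(\eps\kappa dn/8)$. Suppose that, for each $y\in X$, at most $B$ elements $\gamma$ give rise to a pair $(x,U)\in\Sigma$ with $F_Ux=y$. Then the image of $\Sigma$ has at most $nB$ points over $y$. Hence the projection of $\Sigma$ to $X$ has relative volume at most
$$
nB\exp(-\eps\kappa dn/8).
$$
It remains to estimate $B$. We have $\delta(x,y)\le d$, so Proposition~\ref{count} applies at $y$. In the second case $\delta(y,\gamma y)\le\ell+2d$, and we are done.

In the first case write $\gamma y=\exp(H)y$. By \eqref{minmax}, $H$ is a sum of commuting hermitian matrices $H_1$ and $H_2$ with $|H_1|\le R$ and $\|H_2\|\le2d$. Moving the eigenvalues of $H_1$ of absolute value at most one to $H_2$, we may assume that
$$
\rk H_1\le R^2,\qquad\|H_1\|\le R,\qquad\|H_2\|\le3d.
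$$
The matrix $e^{H_1}-1$ has rank at most $R^2$ and norm at most $e^R$. Writing such matrices as products of two rectangular ones, we can divide them into at most $\exp(CnR^3)$ classes of diameter at most $e^{-R}$.

If $\gamma$ and $\gamma'$ belong to the same class, then $e^{-H}e^{H'}$ and its inverse have norm at most $2e^{6d}$. So $\delta(y,\gamma^{-1}\gamma'y)\le7d$. By Proposition~\ref{count}, each class contains at most $\exp(Cdn(\log n)^2)$ elements.
\end{proof}

\section{Embedded balls}

\subsection{}\label{thm1}
\begin{theorem}
There are absolute constants $C_0,C,c>0$ with the following property. Let $X$ be the symmetric space of a group from Table~1, of rank $q\ge C_0(\log n)^3$. Then
$$
\rho(X)\ge\theta\log n-C.
$$
Moreover, for every lattice $\Gamma\subset{\rm Isom}(X)$ we have $\inj_\Gamma(x)\ge\theta\log n-C$ outside a set of relative volume $e^{-cq}$.
\end{theorem}

\begin{proof}
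{\bf 1.} Let $\Gamma$ be a lattice. Fix $\eps\le1/100$ with $\log(c_0/\eps)\ge4$. The function $\sqrt{2r(1-2r/n)}\log(c_0n/r)$ is then increasing for $1\le r\le\eps n$. By Proposition~\ref{small}, outside a set of relative volume $2e^{-n}$, all non-trivial $\eps$-small elements satisfy
$$
\dist(x,\gamma x)\ge\sqrt{2r_0}\,\log n-C.
$$

Apply Proposition~\ref{large}(1) with $R=2\log n$. Since $\kappa\ge cq$, for large $C_0$ the negative term dominates, and the exceptional set has relative volume at most $e^{-n}$. The points which are not good have relative volume at most $2e^{-cq}$. At all remaining points the displayed inequality holds for every $\gamma\ne1$. Multiplying it by $\sqrt\alpha/2$ gives the result.
\medskip

\noindent{\bf 2.} Let $\Gamma$ be discrete of infinite covolume. Fr\k{a}czyk and Gelander \cite{FG} proved that a quotient of infinite volume by a discrete subgroup of a connected center-free simple Lie group of higher rank contains embedded balls of every radius. We apply this to the intersection of $\Gamma$ with the identity component of ${\rm Isom}(X)$. It gives conjugates $\Gamma_j$ of $\Gamma$ whose non-trivial elements in the identity component leave every compact set.

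A subsequence of the $\Gamma_j$ converges in the Chabauty topology to a finite group $F$. A limit of non-trivial elements of the $\Gamma_j$ is non-trivial, because it lies outside the identity component. The function $\inj_F$ is unbounded along a generic ray from a fixed point of $F$. Hence $\inj_\Gamma$ is unbounded as well.
\end{proof}

\subsection{}\label{thm2}
\begin{theorem}
Let $X$ be the symmetric space of $SL_n(\R)$, $SL_n(\C)$, $SL_{n/2}(\HH)$, $Sp_n(\R)$ or $Sp_n(\C)$. Then, as $n\to\infty$,
$$
\rho(X)=\log n+O(1).
$$
The same holds if the infimum defining $\rho(X)$ is restricted to torsion-free lattices.
\end{theorem}

\begin{proof}
These spaces satisfy \eqref{hyp} for large $n$ and have $\theta=1$, so only the upper bound is needed. Let $\F$ be $\R$, $\C$ or $\HH$, and let $\mathfrak o$ be $\Z$, $\Z[i]$ or $\Z[i,j]$, respectively. The group acts on $\F^l$, where $l$ is $n$ or $n/2$. Let $\Gamma$ be the congruence subgroup of level $3$ in the stabilizer of $L=\mathfrak o^l$. It is a torsion-free lattice.

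Any $x\in X$ gives a norm on $\F^l$ for which $L$ has covolume one. By Minkowski's theorem there is a non-zero $v\in L$ with $|v|\le C\sqrt n$. We need a non-zero $\mathfrak o$-linear form $w:L\to\mathfrak o$ with $w(v)=0$ and $|w|\le C\sqrt n$.

In the symplectic cases, take the pairing with $v$. In the linear cases, consider the integral real linear forms which vanish on $v\F$. They form a lattice of rank $(l-1)\dim_\R\F$ and covolume at most $|v|^{\dim_\R\F}$. It contains a non-zero vector of length at most $C\sqrt n$, which is the real part of the required $w$.

The transvection $z\mapsto z+3v\,w(z)$ lies in $\Gamma$. Its singular values over $\F$ are $s$, $s^{-1}$ and $1$, where $s\le1+3|v||w|\le Cn$. In the normalized metric it moves $x$ by $2\log s$. Hence $\inj_\Gamma(x)\le\log n+C$.
\end{proof}

\subsection{}\label{thm3}
\begin{theorem}
Let $X$ be as in Theorem~\ref{thm1} and let $\Gamma\subset{\rm Isom}(X)$ be a lattice. Outside a set of relative volume $e^{-cq}$, every non-trivial $\gamma\in\Gamma$ satisfies
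$$
\delta(x,\gamma x)\ge c\log q.
$$
In particular, for large $n$ every lattice in $SL_n(\R)$ has a conjugate in which all non-central elements satisfy $\|g\|\,\|g^{-1}\|\ge n^c$.
\end{theorem}

\begin{proof}
Take $\eps=q^{-1/10}$. Proposition~\ref{small} gives $\delta(x,\gamma x)\ge\frac12\log(c_0q^{1/10})$ for the non-trivial $\eps$-small elements. In Proposition~\ref{large}(2) take $\ell=c\log q$, with $c$ so small that $e^{C\ell}\le q^{1/10}$. Since $(\log n)^2\le q^{2/3}$, the exponent there is at most $dn(q^{23/30}-cq^{9/10})\le-n$.
\end{proof}

\subsection{}
Theorem~\ref{thm3} gives a geometric reason for the growth of minimal covolumes. For $X=SL_n(\R)/SO(n)$, integration in polar coordinates shows that a $\delta$-ball of radius $T\ge1$ has volume at least $\exp(n^2(cT-C))$ times the volume of the compact dual. So, for large $n$, a single embedded ball accounts for a normalized volume of $n^{cn^2}$. Up to the value of $c$, this is the size of the minimum, which Thilmany \cite{Th} determined using Prasad's formula.

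There is also a geometric counterpart, for these groups, of the finiteness theorem of Borel and Prasad \cite{BP}. For fixed $n\ge3$, the quotients by pairwise non-conjugate lattices in $PSL_n(\R)$ converge to $X$ in the Benjamini--Schramm sense \cite{7s}. Together with Theorem~\ref{thm1} this shows the following. For every $R$, only finitely many conjugacy classes of lattices, in all the groups $PSL_n(\R)$ with $n\ge3$ together, have a quotient without an embedded ball of radius $R$.

\subsection{}\label{rem}
Two questions are not answered here. First, apart from finitely many spaces, condition \eqref{hyp} excludes only $SO(p,q)$, $SU(p,q)$ and $Sp(p,q)$ with $q$ smaller than a constant times $(\log p)^3$. For these groups our flows do not expand fast enough to overcome the count in Proposition~\ref{large}. Second, we have proved that the constant $\theta$ is optimal only for the five families of Theorem~\ref{thm2}. We expect it to be optimal for the other groups in Table~1 as well.

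\end{document}
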